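\documentclass[oneside,english]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fB}{\mathfrak{B}}

\begin{document}

\title[Extension problem for MCF with free boundary]{The extension problem for mean curvature flow with free boundary in dimensions two to six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a mean curvature flow of compact, embedded hypersurfaces in $\R^{n+1}$ with free boundary on a smooth, mean convex support hypersurface. For $n=2$ we show that the flow extends past time $T$ if its mean curvature is $o((T-t)^{-1/2})$. This rate is sharp, and no perimeter bound is needed. For $3\le n\le6$ we construct such flows which become singular in finite time although their mean curvature and perimeter stay bounded. The construction also gives closed, embedded examples for a smooth metric on $\R^{n+1}$ which is Euclidean near the singular point and outside a compact set.
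\end{abstract}

\maketitle

\section{Introduction}

Let $U\subset\R^{n+1}$ be a connected open set with smooth boundary $\Gamma$. A smooth family $\{\Sigma_t\}_{0\le t<T}$ of compact, embedded hypersurfaces in $\overline U$ is a mean curvature flow (MCF) \emph{moving freely in $U$} if its normal velocity is the mean curvature vector, $\partial\Sigma_t=\Sigma_t\cap\Gamma$, and $\Sigma_t$ meets $\Gamma$ at a right angle. By Stahl \cite{S}, such a flow stops at a finite time only if its second fundamental form $A_{\Sigma_t}$ is unbounded. The extension problem asks whether the mean curvature $H_{\Sigma_t}$ must then be unbounded too.

For closed, embedded surfaces in $\R^3$, Li--Wang \cite{LW1} proved that it must. Stronger conclusions follow from the multiplicity one theorems in \cite{LW2,BK,SWX}. For $n\ge7$ the answer is negative: Stolarski \cite{St} showed that some of the singular solutions of Vel\'azquez \cite{V} have bounded mean curvature, and Liu \cite{L} gave closed examples. These examples depend on stable minimal cones. For $3\le n\le6$ there are no such cones, and the answer for closed hypersurfaces is conjectured to be positive. Han \cite{Ha} proved this under an additional bound on the Morse index. For examples in higher codimension, see \cite{SS}.

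Less is known with a free boundary, where the multiplicity one theorem is not yet available (cf. \cite{BH}). Guo \cite{G} proved that if $n=2$ and $\Gamma$ is mean convex (its mean curvature vector points into $U$), then the flow extends provided that
\begin{equation}\label{bounded}
\sup_{0\le t<T}\left(\|H_{\Sigma_t}\|_{L^\infty}+\cH^{n-1}(\partial\Sigma_t)\right)<\infty.
\end{equation}

In this paper we find the sharp rate in Guo's theorem and show that the theorem is special to surfaces. In Theorem \ref{surfaces} we prove that, for $n=2$ and mean convex $\Gamma$, condition \eqref{bounded} can be replaced by
\begin{equation}\label{small}
\lim_{t\nearrow T}\frac1{\sqrt{T-t}}\int_t^T\|H_{\Sigma_{t'}}\|_{L^\infty}\,dt'=0.
\end{equation}
This holds if $\|H_{\Sigma_t}\|_{L^\infty}$ is $o((T-t)^{-1/2})$, or if it is square integrable in time. A shrinking hemisphere has $|H_{\Sigma_t}|=(T-t)^{-1/2}$, so the rate cannot be improved. The rate is the main gain here, since for bounded $H$ the perimeter can be estimated by the first variation formula (cf. \cite[Section 3]{Ed}).

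Our principal result is Theorem \ref{counter}: \emph{for each $3\le n\le6$ there is a compact, embedded MCF, moving freely in a bounded, smooth, strictly mean convex domain, which satisfies \eqref{bounded} and for which}
\begin{equation}\label{rate}
C^{-1}e^{(T-t)^{-13}}\le\|A_{\Sigma_t}\|_{L^\infty}\le Ce^{(T-t)^{-13}}.
\end{equation}
The singularity is one interior point, modeled on the unstable minimal cone over $\mathbb S^1\times\mathbb S^{n-2}$. In Theorem \ref{closed} we obtain the same singularity for a closed, embedded flow, after changing the metric of $\R^{n+1}$ on a compact set away from the singular point. Thus the extension conjecture in dimensions $3\le n\le6$ is false in its free boundary, local and Riemannian forms. We do not settle it for closed hypersurfaces in the Euclidean metric, and our domain is not claimed to be convex or real analytic.

The proof for surfaces uses the positivity of the distance between neighboring sheets, as in \cite{LW1,G,BK}. Under \eqref{small} the sheets hardly move at the parabolic scale, so a comparison with the heat equation is enough.

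For the examples we start from a flow with a persistent conical point. We replace its vertex by a smooth minimal hypersurface of size $e^{-(T-t)^{-13}}$. This hypersurface has infinite index, so we do not solve an initial value problem. Instead we solve the equation with no initial or boundary conditions, by means of a Carleman estimate, and choose $\Gamma$ afterwards: it is swept out by the trajectories of the boundary points. The use of Carleman estimates and duality comes from control theory \cite{FI}, and the way we combine two estimates follows \cite{Bu}. The solutions are relatives of Tychonoff's solution of the heat equation. Huang--Zhao \cite{HZ} used solutions of that type, built from power series, to disprove local unique continuation in their study of cylindrical singularities.

The paper is organized as follows. Section \ref{prelim} collects tools. Section \ref{sheets} treats surfaces. Section \ref{cone} constructs the flow with a conical point, together with a mean convex domain adapted to it. Sections \ref{linear} and \ref{nonlinear} smooth out the conical point. The three theorems are stated and proved in Section \ref{main}.

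\section{Preliminaries}\label{prelim}

This section has two independent topics.
\begin{enumerate}
\item Compactness and regularity for surfaces, used in Section \ref{sheets}.
\item The cone over $\mathbb S^1\times\mathbb S^{n-2}$, its smoothing, and estimates for the Jacobi operator, used from Section \ref{cone} on.
\end{enumerate}
Balls are centered at the origin $O$ unless a center is given. We begin with four known results.

\begin{lem}[Known Facts for Surfaces]\label{facts}
Let $n=2$.
\begin{enumerate}
\item Let $\{\Sigma_t\}_{0\le t<T}$ move freely in $U$, let $P\in\overline U$ and $\lambda_i\to0$, and put $\Sigma^i_\tau=\lambda_i^{-1}(\Sigma_{T+\lambda_i^2\tau}-P)$. For each $R$ and large $i$, the areas of $\Sigma^i_\tau\cap B_R$, $-3\le\tau\le-2$, are bounded by a constant independent of the sequence, and
\[
\int_{-3}^{-2}\int_{\Sigma_\tau^i\cap B_R}\Big|\vec H+\frac{X^\perp}{2|\tau|}\Big|^2d\cH^2d\tau\to0.
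\]
\item Let $\{\Sigma^i_\tau\}_{-2\le\tau<0}$ be smooth flows, properly embedded in a ball $B$. Suppose either that they have no boundary and $\Pi$ is a plane, or that they have free boundary on surfaces converging smoothly to a plane and $\Pi$ is a half-plane with free boundary on that plane. If
\[
\limsup_i\,\sup_\tau\int_{\Sigma^i_\tau}\varphi\le\int_\Pi\varphi\qquad\text{for all }0\le\varphi\in C_c(B),
\]
then on each smaller ball, $A_{\Sigma^i_\tau}$ and its derivatives are bounded uniformly for large $i$ and $-1\le\tau<0$.
\item If $\Sigma$ is a $C^2$ surface properly embedded in $B_{R'}$ and $R<R'\le2R$, then
\[
\int_{\Sigma\cap B_R}|A|^2\le C\Big(\int_\Sigma H^2+\operatorname{genus}(\Sigma)+\frac{\cH^2(\Sigma)}{(R'-R)^2}\Big).
\]
\item If $\Sigma$ is a $C^2$ surface properly embedded in $B_R(x)$ and $r<R$, then $r^{-2}\cH^2(\Sigma\cap B_r(x))\le C(R^{-2}\cH^2(\Sigma)+\int_\Sigma H^2)$.
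\end{enumerate}
\end{lem}

Item (1) follows from the monotonicity formulas of Huisken and Buckland \cite{Hu,B}; see \cite[Section 2]{G}. Item (2) is the local regularity theorem of White \cite{Wh} and Edelen \cite[Section 8]{Ed}, since the hypothesis makes the (reflected) Gaussian density ratios at a small fixed scale at most $1+\varepsilon$. Item (3) is Ilmanen's local Gauss--Bonnet estimate \cite[Theorem 3]{I}, and (4) is Simon's monotonicity inequality \cite{Si}.

We also need a standard small energy lemma, in a form which allows for the error made in straightening $\Gamma$.

\begin{lem}[Small Energy]\label{energy}
There are $\epsilon,C>0$ with the following property. Let $\Sigma$ be a $C^2$ surface properly embedded in $B_2$, with $|H|\le\epsilon(1+|A|)$ and $\int_\Sigma|A|^2\le\epsilon$. Then around each $x\in\Sigma\cap B_1$ it contains a graph over the disk of radius $\epsilon$ in $T_x\Sigma$ whose $W^{2,4}$ norm is at most $C$.
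\end{lem}

\begin{proof}
Fix a small $\eta>0$. For $x\in\Sigma\cap B_{3/2}$, let $\varrho(x)\le\frac1{10}$ be the largest radius of an intrinsic ball about $x$ on which the normal stays within $\eta$ of its value at $x$. This ball contains a graph $u$ over a disk of radius $\varrho(x)/2$, and $|\Delta u|\le C(\eta+\epsilon)|D^2u|+C\epsilon$. After scaling $\varrho(x)$ to $1$, the Calder\'on--Zygmund estimate bounds $D^2u$ in $L^8$ on the disk of radius $1/3$. Interpolation with $L^2$ gives $\|D^2u\|_{L^4}\le C\epsilon^{1/6}$ there. Hence the normal oscillates by at most $C\epsilon^{1/6}$ on the intrinsic ball of radius $\varrho(x)/4$.

It remains to bound $\sup(\frac32-|x|)/\varrho(x)$. Suppose that it exceeds $100$, and choose $x$ at which at least half of it is attained. Then $\varrho(x)<\frac1{20}$, and $\varrho\ge\varrho(x)/3$ on the intrinsic ball of radius $2\varrho(x)$ about $x$. So the normal oscillates on that ball by at most $C\epsilon^{1/6}<\eta$, contrary to the definition of $\varrho(x)$.
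\end{proof}

For the second topic let $3\le n\le6$. Write $r$ for the distance to $O$ and
\[
j^kv=(v,\,r\nabla v,\dots,r^k\nabla^kv).
\]
We denote by $C^{k,\alpha}_\beta$ the scale-invariant H\"older space of functions of size $O(r^\beta)$. Let
\[
\cC=\{(x',x'')\in\R^2\times\R^{n-1}:\ |x''|^2=(n-2)|x'|^2\}\setminus\{O\},
\]
and let $\Lambda$ be its link. The cone $\cC$ is minimal, with Jacobi operator
\[
L_\cC=\partial_r^2+\frac{n-1}r\partial_r+\frac{\Delta_\Lambda+n-1}{r^2}.
\]
Let $\varphi_j$ be orthonormal eigenfunctions of $-\Delta_\Lambda$, with eigenvalues $0=\kappa_0<\kappa_1=n-1\le\kappa_2\le\cdots$. Then $r^a\varphi_j$ is a Jacobi field when $a(a+n-2)=\kappa_j-(n-1)$. For $j\ge1$ the roots satisfy $a_j^+\ge0$ and $a_j^-\le2-n$. For $j=0$ they are $\gamma\pm i\omega$, where
\[
\gamma=1-\frac n2,\qquad\omega^2=n-1-\frac{(n-2)^2}4>0.
\]

The next lemma is classical (cf. \cite{A,Mz}). We include the argument because we need its details.

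\begin{lem}[Smoothing of the Cone]\label{bubble}
There is a smooth, properly embedded, $O(2)\times O(n-1)$-invariant minimal hypersurface $S\subset\{r\ge1\}$ which, outside a compact set, is the normal graph over $\cC$ of a function $f$ with $|j^kf|\le C_kr^\gamma$. Its profile curve $(a,b)=(|x'|,|x''|)$ starts at $(0,1)$, and for $a>0$ it makes an angle $\alpha\in(0,\frac\pi2)$ with the $a$-axis.
\end{lem}

\begin{proof}
Solve $\frac{b''}{1+b'^2}+\frac{b'}a=\frac{n-2}b$ with $b(0)=1$ and $b'(0)=0$. We have $b''>0$ wherever $b'=0$, and $b''<0$ wherever $b'>(n-2)a$. So $b$ exists for all $a\ge0$ and is increasing. Let $\phi$ be the polar angle of $(a,b)$, let $\psi=\alpha-\phi$, and let $w(\phi)=\cos\phi\,\sin^{n-2}\phi$. If a dot denotes $r$ times the arclength derivative, then
\[
\dot\phi=\sin\psi,\qquad\dot\psi=-n\sin\psi+\frac{w'}w\cos\psi,\qquad(w\cos\psi)^{\textstyle\cdot}=nw\sin^2\psi.
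\]
By the last identity, the orbit stays in a compact part of $(0,\frac\pi2)\times(-\frac\pi2,\frac\pi2)$ and converges to the only equilibrium there, which is $\cC$. The eigenvalues at the equilibrium are $-\frac n2\pm i\omega$. This gives the decay of $f$.
\end{proof}

Let $L=\Delta_S+|A_S|^2$ and $\ell=1+\log r$. Norms without a subscript are $L^2$ norms. For a function on $S$ put $[f]=\|rf\|+\int_Sr^\gamma|f|$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{bracket}
[f]\le C\|r\ell f\|,\qquad\text{and}\qquad[f]\le CR\|f\|\quad\text{if }\operatorname{supp}f\subset\overline B_R.
\end{equation}

\begin{lem}[Elliptic Estimates]\label{elliptic}
Let $v\in C_c^\infty(S)$.
\begin{enumerate}
\item $\|v/(r\ell)\|\le C[Lv]$.
\item If $\operatorname{supp}v\subset\overline B_R$, then $\|j^2v\|\le CR^2\|Lv\|$.
\end{enumerate}
Moreover, $L:C^{2,\alpha}_{\beta}(S)\to C^{0,\alpha}_{\beta-2}(S)$ has a bounded right inverse for $\beta=\gamma+\frac14$.
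\end{lem}

\begin{proof}
Expand $v$ in spherical harmonics on $\mathbb S^1\times\mathbb S^{n-2}$ and write $v=v_0+v_1$, where $v_0$ is the invariant part. Let $s$ be arclength on the profile curve.

Translations give Jacobi fields of bidegrees $(1,0)$ and $(0,1)$, whose radial parts $\sin\alpha$ and $\cos\alpha$ are positive for $s>0$. The form $-\int vLv$ increases with the bidegree. So on a component of $v_1$ with radial part $f$, it is at least
\[
\int_0^\infty p^2\,|(f/p)'|^2\,ab^{n-2}\,ds,
\]
where $p=\cos\alpha$ if the second degree is positive and $p=\sin\alpha$ otherwise. The weight $p^2ab^{n-2}$ is comparable to $s$ or $s^3$ near $0$, and to $s^{n-1}$ near infinity. As $n\ge3$, Hardy's inequality gives $\|v_1/r\|^2\le-C\int v_1Lv_1$. Therefore $\|v_1/r\|\le C\|rLv\|$.

On invariant functions $L$ is an ordinary differential operator, and at infinity it is an integrable perturbation of $L_\cC$. So all its solutions are $O(r^\gamma)$ on $\{s\ge s_0\}$, for any fixed $s_0>0$. Variation of constants from infinity gives $|v_0|\le Cr^\gamma\int_Sr^\gamma|Lv|$ there. For small $s_0$ the Dirichlet problem on $\{s\le s_0\}$ is coercive, which bounds the norm of $v_0$ on that set by $C[Lv]$.

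Since $r^{\gamma-1}/\ell\in L^2(S)$, we obtain (1). Since $\|r^\gamma\|_{L^2(S\cap B_R)}\le CR$, in case (2) we obtain $\|v\|\le CR[Lv]\le CR^2\|Lv\|$. The estimate $\|j^2v\|\le C(\|r^2Lv\|+\|v\|)$ finishes (2).

Finally, $\beta$ is not the real part of any of the roots above. So $L$ is Fredholm, and its cokernel consists of the Jacobi fields of size $O(r^{2-n-\beta})=O(r^{\gamma-1/4})$ (see \cite{LMc,Ma}). If such a field $v$ is cut off at radius $R$, then $[L(\chi v)]=O(R^{-1/4})$. By (1), $v=0$.
\end{proof}

\begin{lem}[Parabolic Estimates]\label{heat}
For $v\in C_c^\infty(S\times\R)$ and $f=(\pm\partial_\varsigma-L)v$, where $\varsigma$ is the variable in $\R$, we have
\[
\|Lv\|\le\|f\|,\qquad\|v/(r\ell)\|\le C\|r\ell f\|.
\]
\end{lem}

\begin{proof}
The first inequality holds because $\partial_\varsigma v$ and $Lv$ are orthogonal. For the second, by Plancherel's theorem it suffices to treat $f=(i\xi-L)v$ on $S$, uniformly in $\xi\ne0$. Put $X=\|v/(r\ell)\|$ and $Y=\|r\ell f\|$. The imaginary part of $\int f\bar v$ gives $|\xi|\|v\|^2\le XY$. This settles the case $|\xi|\ge1$.

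Otherwise let $R=|\xi|^{-1/2}$, and let $\chi$ be a cutoff between $B_R$ and $B_{2R}$. On the support of $\nabla\chi$, the interior estimate bounds the norm of $\nabla v$ by $C(R^{-1}\|v\|+Y)$. Apply Lemma \ref{elliptic}(1) and \eqref{bracket} to
\[
L(\chi v)=-\chi f+i\xi\chi v+[L,\chi]v,
\]
and use $r\ge R$ on the support of $1-\chi$. We get $X\le C(Y+R^{-1}\|v\|)\le C(Y+\sqrt{XY})$, and hence $X\le CY$.
\end{proof}

\section{Separation of Sheets in Dimension Two}\label{sheets}

In this section $n=2$, $\Gamma$ is mean convex, and $\{\Sigma_t\}_{0\le t<T}$ moves freely in $U$ and satisfies \eqref{small}. We fix $P\in\overline U$ and show that the curvature stays bounded near $P$.

If $P\in\Gamma$, we use Fermi coordinates centered at $P$, in which $U=\{x_3>0\}$ and the metric is Euclidean at the origin. Let $\bar\Sigma_t$ be the union of $\Sigma_t$ with its mirror image in $\{x_3=0\}$. By the free boundary condition, it is an embedded $C^2$ surface. If $P\in U$, let $\bar\Sigma_t=\Sigma_t-P$. Given $\lambda_i\to0$, put $\bar\Sigma^i_\tau=\lambda_i^{-1}\bar\Sigma_{T+\lambda_i^2\tau}$. We measure these surfaces in the Euclidean metric of the coordinates.

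\begin{prop}[Convergence to a Multiple Plane]\label{compact}
There is an integer $k_0$ with the following property. For every sequence $\lambda_i\to0$ there are a subsequence, a plane $\Pi\ni O$, an integer $m\ge0$, and a locally finite set $\fS\subset\Pi$ with at most $k_0$ points in $B_1$, such that uniformly for $-1\le\tau<0$:
\begin{itemize}
\item $\bar\Sigma^i_\tau$ converges locally in the Hausdorff sense to $\Pi$, or to the empty set if $m=0$;
\item near each compact subset of $\Pi\setminus\fS$, it consists of $m$ graphs $u_i^1<\dots<u_i^m$ which tend to zero in $C^2$.
\end{itemize}
If $m\le1$ for some sequence, then $A_{\Sigma_t}$ stays bounded near $P$.
\end{prop}

\begin{proof}
Let $\Sigma_\tau^i$ be as in Lemma \ref{facts}(1). By \eqref{small},
\begin{equation}\label{still}
\int_{-3}^0\|H_{\Sigma^i_\tau}\|_{L^\infty}d\tau\to0.
\end{equation}
So we can choose $\tau_i\in[-3,-2]$ at which $\|H\|_{L^\infty}\to0$ and $\int_{B_R}|X^\perp|^2\to0$ for every $R$. The rescaled Fermi coordinates converge smoothly to Euclidean ones. Hence $\bar\Sigma^i_{\tau_i}$ satisfies $|H|\le o(1)(1+|A|)$ on bounded sets.

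The genus of $\bar\Sigma^i_{\tau_i}$ is bounded, since it is an open subset of the double of $\Sigma_0$. By Lemma \ref{facts}(3), its energy $e(R)=\int_{B_R}|A|^2$ satisfies
\[
e(R)\le\tfrac12e(R')+C(R_0)(R'-R)^{-2},\qquad R_0\le R<R'\le2R_0,
\]
for large $i$. The usual iteration gives $e(R_0)\le C'(R_0)$, with a constant independent of the sequence.

After passing to a subsequence, energy at least $\epsilon$ concentrates only on a locally finite set $\fS$, with at most $k_0$ points in $B_1$. By Lemma \ref{energy} and the strong maximum principle, $\bar\Sigma^i_{\tau_i}$ converges in $C^1$ away from $\fS$, with finite multiplicity, to an embedded minimal surface on which $X^\perp=0$. The radial direction lies in the kernel of its second fundamental form, so the limit is totally geodesic. Being embedded, it is empty or a single plane $\Pi\ni O$ with $\fS$ removed. By Lemma \ref{facts}(4), no area concentrates on $\fS$, the convergence holds in the Hausdorff sense, and $\fS\subset\Pi$.

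If $P\in\Gamma$ and $m\ge1$, then $\Pi$ is symmetric in $\{x_3=0\}$. If it is orthogonal to this plane, then each sheet crossing the plane is the double of a piece of surface with free boundary. Otherwise $\Pi=\{x_3=0\}$. In that case no sheet meets $\Pi$, since it would do so orthogonally. So $m$ is even, and the upper $m/2$ sheets are pieces of the original surface without boundary.

Now follow the sheets over a small ball along normal trajectories. By \eqref{still}, every point moves by $o(1)$ up to time $0$. The area element decreases along the trajectories. Thus Lemma \ref{facts}(2) applies to each sheet separately, and each remains a single graph converging smoothly to $\Pi$. By \eqref{still} again, no other part of the surface enters a slightly smaller ball. This proves the two assertions. If $m=1$, then Lemma \ref{facts}(2) applies in the same way to the whole flow in $B_1$. If $m=0$, the flow avoids a neighborhood of $P$ near time $T$.
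\end{proof}

\begin{prop}[Multiplicity One]\label{one}
For some sequence we have $m\le1$.
\end{prop}

\begin{proof}
Suppose that $m\ge2$ for every limit. Fix $r_0\in(0,\frac18)$ so that, given a plane $\Pi\ni O$ and any $k_0$ points, some ball $B_{2r_0}(x)$ with $x\in\Pi\cap B_{1/4}$ misses these points.

Let $\hat\Sigma_t=(T-t)^{-1/2}\bar\Sigma_t$. For $x\in\hat\Sigma_t$, let $\mathfrak s(x)$ be the distance to the nearest other point of $\hat\Sigma_t$ on the normal line at $x$, truncated at $1$. For $t$ near $T$, embeddedness gives
\[
D(t):=\sup_{x\in\hat\Sigma_t\cap B_{1/2}}\ \inf_{\hat\Sigma_t\cap B_{r_0}(x)}\mathfrak s\ \in(0,1].
\]
Let $c_0>0$ be the minimum of the planar heat flow $(e^{t\Delta}\mathbf 1_{B_{r_0/2}(x)})(y)$ over $|x|,|y|\le1$ and $\frac12\le t\le1$. Put $\theta=(c_0/32)^2$. We claim that
\begin{equation}\label{double}
D(T-\theta(T-t))\ge2D(t)\qquad\text{for all $t$ near $T$}.
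\end{equation}
Iterating \eqref{double} contradicts $D\le1$.

Suppose that \eqref{double} fails at times $t_i\to T$. Apply Proposition \ref{compact} with $\lambda_i=\sqrt{T-t_i}$, and write $D_i=D(t_i)$. On a sheet, $\mathfrak s$ is $1+o(1)$ times the vertical distance to the closest other sheet. Choose balls $B_{r_0}(x_i)$ as in the definition of $D$, on which $\mathfrak s\ge D_i/2$. We may assume $x_i\to x\in\Pi$. It follows that $D_i\to0$. Moreover, on each compact subset of $\Pi\cap B_{r_0/2}(x)\setminus\fS$, every gap $g=u_i^{j+1}-u_i^j$ satisfies $g(\cdot,-1)\ge D_i/4$ for large $i$.

Subtracting the graph equations of two sheets gives
\begin{equation}\label{gap}
\partial_\tau g\ge a^{kl}\partial_{kl}g+b\cdot\nabla g+cg,\qquad|a^{kl}-\delta^{kl}|+|b|+|c|\to0,
\end{equation}
uniformly over compact subsets of $\Pi\setminus\fS$. Equality holds, except when $P\in\Gamma$, $\Pi=\{x_3=0\}$ and $g$ is the middle gap. That gap is twice the height of a sheet above $\Gamma$. By mean convexity, $\Gamma$ is a static subsolution of the graph equation, so \eqref{gap} holds in this case too.

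Choose $x'\in\Pi\cap B_{\sqrt\theta/4}$ such that $B_{2r_0\sqrt\theta}(x')$ misses $\fS$. Let $K\subset\Pi\setminus\fS$ be a smooth compact domain. Let $z$ solve the heat equation on $K$ with zero boundary values and with $z(\cdot,-1)=\varphi$, where $0\le\varphi\le1$ is smooth and compactly supported in $B_{r_0/2}(x)\cap\operatorname{int}K$. Points have zero capacity in the plane. So we can fix $K$ and $\varphi$ such that $z(\cdot,-\theta)>c_0/2$ on the closed disk of radius $\frac32r_0\sqrt\theta$ about $x'$.

Since $g>0$, the maximum principle and \eqref{gap} give $4g/D_i\ge z-o(1)$. Hence at time $-\theta$ all gaps are at least $c_0D_i/8$ on that disk. After dilating by $\theta^{-1/2}$ we obtain $D(T-\theta(T-t_i))\ge c_0D_i/(16\sqrt\theta)=2D_i$ for large $i$, a contradiction.
\end{proof}

\section{A Flow with a Persistent Conical Point}\label{cone}

From now on $3\le n\le6$. In this section we construct a piece of a self-expander which is asymptotic to $\cC$ at $O$. Its boundary has to move with nonzero speed, so that it sweeps out a smooth hypersurface, and this hypersurface has to be part of the boundary of a mean convex domain. We first arrange both properties for the linearized problem, in which $h$ is the height over $\cC$ and $J$ is the speed. Let $\vartheta$ be the angle in $\R^2$. Then $r^{a_*}e^{4i\vartheta}$ is a Jacobi field, where $a_*>4$ solves $a_*(a_*+n-2)=15(n-1)$.

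\begin{lem}[A Jacobi Field Positive on a Boundary]\label{jacobi}
There are a smooth, bounded, open set $\Omega_0\subset\cC$ containing all points of $\cC$ near $O$, and a smooth function $h$ on $\cC$ with bounded support, such that with $J=h-r\partial_rh$:
\begin{enumerate}
\item $L_\cC h=0$ near $\overline{\Omega}_0$;
\item $h=c\,r^{a_*}\cos(4\vartheta-\vartheta_0)+O(r^{a_*+1})$ as $r\to0$, with $c\ne0$ and with the corresponding estimates for all derivatives;
\item $J>0$ on $\partial\Omega_0\subset\cC$, and $0$ is a regular value of $J$ in $\Omega_0$.
\end{enumerate}
\end{lem}

\begin{proof}
By Carath\'eodory's theorem there is a finite sum $\mathfrak m=\sum c_i\delta_{z_i}$, with $c_i>0$ and $z_i\in\Lambda$, which has total mass $|\Lambda|$ and annihilates every $\varphi_j$ with $j\ge1$ and $a_j^+<a_*+1$. Define
\[
G=-\mathbf 1_{\{r\ge1\}}\frac{r^\gamma\sin(\omega\log r)}\omega+\sum_{j\ge1}\Big(\int\varphi_j\,d\mathfrak m\Big)\frac{\min\{r^{a_j^+},r^{a_j^-}\}}{a_j^+-a_j^-}\,\varphi_j.
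\]
The derivative of each radial factor jumps by $-1$ at $r=1$. Thus $L_\cC G=-\sum c_i\delta_{z_i}$ in the sense of distributions. So $G$ is smooth away from the $z_i$, and near $z_i$ it is positive and comparable to $|x-z_i|^{2-n}$. Also $G=O(r^{a_*+1})$ as $r\to0$. At infinity the sum is $O(r^{2-n})=o(r^\gamma)$. Hence there is $R>1$ with $G>0$ on $\{r=R\}$.

For small $\eta>0$ let
\[
J_0(x)=G(x)+\eta\int_1^{2R}G(x/s)\,ds.
\]
Since $G$ is bounded below on bounded sets, $J_0$ is lower semicontinuous and is positive on $\{r=R\}$. It is a smooth Jacobi field away from the segments $[z_i,2Rz_i]$. On these segments it equals $+\infty$, because $n\ge3$. Thus $J_0>0$ on a thin, smooth, closed neighborhood of the union of $\{r=R\}$ and the segments. Let $\Omega_0$ be the complement of this neighborhood in $\cC\cap B_R$.

Put $J=J_0+r^{a_*}(b_1\cos4\vartheta+b_2\sin4\vartheta)$. The two added fields have no common zero. So by Sard's theorem, (3) holds for almost every small $(b_1,b_2)\ne0$. The complement of the segments in $\cC\cap B_R$ is star-shaped, and on it we define
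\[
h(x)=-\int_0^1J(sx)\,s^{-2}ds.
\]
This is a Jacobi field, it satisfies (2), and $h-r\partial_rh=J$. Finally, cut off $h$ outside a neighborhood of $\overline\Omega_0$.
\end{proof}

The domain $\Omega_0$ is not mean convex. We replace it by a small ball together with a thin tube around the zero set of $J$, attached in the manner of Lawson--Michelsohn \cite{LMi}. Below, the mean curvature of a boundary is the divergence of its outward unit normal $\mathbf n$.

\begin{lem}[A Mean Convex Domain]\label{domain}
There is a bounded, smooth, strictly mean convex domain $W\ni O$ in $\R^{n+1}$ such that $\overline W\cap\cC\subset\Omega_0$, the boundary $\partial W$ meets $\cC$ orthogonally, and, with $\Omega=W\cap\cC$,
\begin{equation}\label{weighted}
J\ne0\quad\text{and}\quad H_{\partial\Omega}+\frac{\partial_{\mathbf n}J}J>0\qquad\text{on }\partial\Omega.
\end{equation}
\end{lem}

\begin{proof}
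The set $Z=\Omega_0\cap\{J=0\}$ is a smooth hypersurface of $\cC$, and $Z\cup\{O\}$ is compact. The statement is invariant under dilation. So we may assume that $\cC\cap B_3\subset\Omega_0$, and that near $\mathbb A=\{\frac12\le|x|\le2\}$ a multiple of $J$ is as close as we wish to $r^{a_*}\cos(4\vartheta-\vartheta_0)$. The zero set of the latter function is a regular cone.

Hence there is a smooth function $\psi$ on $\R^{n+1}$, $C^3$-close to $|x|^2-1$, whose gradient is tangent to $\cC$ along $\cC$ and tangent to $Z$ along $Z\cap\mathbb A$. To obtain it, correct the normal derivative along $Z$ within $\cC$, and extend the correction constantly along the normals of $\cC$ before cutting it off. The function $\psi$ is strictly convex both on $\mathbb A$ and on $\cC\cap\mathbb A$. On $\cC\cap\mathbb A$ the quotient $\nabla\psi\cdot\nabla J/J$ extends smoothly across $Z$. It is close to $2a_*$, and so is positive.

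Near $Z\setminus B_{1/2}$, let $\xi$ be the signed distance to $\cC$, and let $s$ be the signed distance within $\cC$ from the foot point to $Z$. Put $\varrho=\sqrt{\xi^2+s^2}$ and $e=(s\nabla\xi-\xi\nabla s)/\varrho$. Then $\nabla\varrho$ and $e$ are orthonormal up to $O(\varrho)$, and $\nabla^2\varrho=\varrho^{-1}e\otimes e+O(1)$. Fix a smooth $F\le0$ which equals $-\log\log(1/\varrho)$ near $0$ and vanishes for $\varrho\ge\varrho_0$, where $\varrho_0$ is small. Near $0$ we have
\[
F'=\frac1{\varrho\log(1/\varrho)},\qquad F''=-\frac{F'}\varrho+F'^2<0.
\]
For $\eta>0$ let $\psi_\eta=\psi+\eta F(\varrho)$. Let $W$ be the component containing $O$ of
\[
B_{3/4}\cup\{|x|>\tfrac12:\ \psi_\eta<0\}.
\]
Then $\overline W\cap\cC\subset\Omega_0$. The boundary of $W$ misses $Z$, and $\nabla\psi_\eta$ is tangent to $\cC$ along $\cC$.

It remains to show that $\nabla\psi_\eta\ne0$ on $\partial W$, and that
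\[
I_1(f)=\operatorname{tr}_{T\partial W}\nabla^2f,\qquad I_2(f)=\operatorname{tr}_{T\partial\Omega}\nabla_\cC^2f+\frac{\nabla f\cdot\nabla J}J
\]
are positive for $f=\psi_\eta$. Let $\top$ denote projection to the respective tangent space. Since $J/s$ is smooth and nonzero near $Z$,
\begin{align*}
I_1(F(\varrho))&=F''|\nabla^\top\varrho|^2+\varrho^{-1}F'|e^\top|^2+O(F'),\\
I_2(F(\varrho))&=F''|\nabla^\top\varrho|^2+\varrho^{-1}F'+O(F').
\end{align*}
In the first two cases below, $\varrho_1$ is small and independent of $\eta$.

\emph{Case 1} ($\varrho\le\varrho_1$ and $x\in\mathbb A$). Here $I_k(\psi)>0$. The products $\nabla\psi\cdot\nabla\xi$ and $\nabla\psi\cdot\nabla s$ are $O(\varrho)$. So $|\nabla\psi_\eta|\ge c(1+\eta F')$ and $|e^\top|^2=1+O(\varrho)$. It follows that $I_k(F(\varrho))\ge F'^2-CF'>0$.

\emph{Case 2} ($\varrho\le\varrho_1$ and $|x|\ge2$). On $\partial W$ we have $\eta|F|=\psi\ge1$. So $\eta F'\ge F'/|F|$, which tends to infinity as $\varrho\to0$. The unit normal of $\partial W$ is therefore close to $\nabla\varrho$, and $\eta I_k(F(\varrho))\ge\eta F'/(2\varrho)$. This dominates $|I_k(\psi)|\le C/\varrho$.

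\emph{Case 3} (the remaining points). Here $\psi_\eta\to\psi$ smoothly as $\eta\to0$. Near $\{\psi=0\}$ we have $\nabla\psi\ne0$ and $I_k(\psi)\ge c>0$. So it suffices to take $\eta$ small.
\end{proof}

Fix bounded open sets $V_3\Subset V_2\Subset V_1\Subset V$ containing $\overline W\cup\overline\Omega_0$, such that $\overline V$ misses the support of $L_\cC h$.

\begin{prop}[The Singular Flow]\label{background}
For small $\varepsilon>0$ there are bi-Lipschitz maps $\Psi_t$ of $\R^{n+1}$, defined for $t$ near $0$ and smooth in $(x,t)$ for $x\ne O$, such that:
\begin{enumerate}
\item $|\partial_t^iD^k(\Psi_t(x)-x)|\le C_{ik}\,\varepsilon|x|^{3-k}$;
\item $\Sigma_t^*=\Psi_t(\cC)$ moves by mean curvature over a neighborhood of $\overline V\cap\cC$;
\item $H_{\Sigma_0^*}\circ\Psi_0=\frac12\varepsilon^2(J+O(\varepsilon))$, smoothly on compact subsets of $V\cap\cC$.
\end{enumerate}
\end{prop}

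\begin{proof}
We follow Caffarelli--Hardt--Simon \cite{CHS}. Take $R$ with $\overline V\subset B_R$, and take $\beta\in(3,4)$ different from all $a_j^+$. Then $L_\cC:C^{2,\alpha}_\beta\to C^{0,\alpha}_{\beta-2}$ has a bounded right inverse $\mathcal T$ on $\cC\cap\overline B_{2R}$. For the normal graph of $u$, with unit normal $\nu_u$, write
\[
H(u)-\tfrac\varepsilon2X\cdot\nu_u=L_\cC u+\mathcal N_\varepsilon(u).
\]
We have $\mathcal N_\varepsilon(0)=0$. Since $\beta>1$, the map $\mathcal N_\varepsilon$ has Lipschitz constant $O(\varepsilon)$ on balls of radius $O(\varepsilon)$. So the equation $u=\varepsilon h-\mathcal T\mathcal N_\varepsilon(u)$ has a solution $u=\varepsilon h+O(\varepsilon^2)$. Schauder estimates give the same expansion for all derivatives in $B_{3R/2}$.

Wherever $L_\cC h=0$, the graph satisfies $H=\frac\varepsilon2X\cdot\nu_u$, so its dilates by $\sqrt{1+\varepsilon t}$ move by mean curvature. Since $X\cdot\nu_u=\varepsilon J+O(\varepsilon^2)$, this also gives (3). Extend $u\nu$ from $\cC\cap B_R$ to a vector field $Y$ on $\R^{n+1}$ with bounded support and $|D^kY|\le C_k\varepsilon|x|^{3-k}$. Put $\Psi_t(x)=x+\sqrt{1+\varepsilon t}\;Y(x/\sqrt{1+\varepsilon t})$.
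\end{proof}

\section{The Linearized Equation}\label{linear}

We now insert a small copy of $S$ at the conical point of $\Sigma^*_t$ and invert the linearized operator. The singular time will be $t=0$. The number $\varepsilon$ is small and fixed. For $-t_1<t<0$ put
\[
\mu=\frac1{|t|},\qquad\lambda=e^{-\mu^{13}},\qquad\sigma=-\frac{\lambda'}\lambda=13\mu^{14},\qquad\rho=\mu^{-9}.
\]
We work on
\[
\cD=\{(y,t)\in S\times(-t_1,0):\ \lambda y\in V\},
\]
with the measure $d\cH^n(y)\,dt$. Here $r=|y|$. The quantity $d=\lambda r$ is the distance to $O$ before rescaling, and it is bounded on $\cD$. Our weight is
\[
\Phi=K(d/\rho)^{4/3},
\]
where $K\ge1$ is fixed in Proposition \ref{carleman}. The exponents are chosen so that
\begin{equation}\label{scales}
\sigma\rho^2\to0\quad\text{as }t\to0,\qquad\Phi\le CK\mu^{12}=o(\log(1/\lambda)).
\end{equation}
The first relation says that the flow is almost static at scales below $\rho$. The second says that a loss of $e^\Phi$ is smaller than any power of $1/\lambda$. We decrease $t_1$ whenever necessary, and write
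\[
f=\cO(g)\quad\text{if}\quad|j^k\partial_t^if|\le C_{ik}\,\sigma^ig\quad\text{for all }i,k.
\]

Let $\nu$ be the unit normal of $S$. We look for the flow in the form
\[
X_v(y,t)=\Psi_t\big(\lambda(y+v(y,t)\nu(y))\big).
\]
For $r>2$, let $\pi(y)\in\cC$ be the point with the same norm as $y$ and the same angles in $\mathbb S^1\times\mathbb S^{n-2}$. On $\{d\ge\rho\}$ we also use the coordinates $x=\lambda\pi(y)\in\cC$, for which $|x|=d$.

\begin{lem}[Structure of the Equation]\label{equation}
If $|j^2v|/r$ is small, then $X_v$ parametrizes an MCF if and only if
\begin{equation}\label{eq}
E+\cP v+r^{-1}Q(y,t,j^2v/r)=0,
\end{equation}
where the terms have the following properties.
\begin{enumerate}
\item $E=\cO(\sigma\lambda^2r^\gamma)$.
\item $Q$ vanishes to second order at $0$ in its last variable. It is $\cO(\sigma)$, as are all its derivatives in that variable.
\item The linear operator $\cP$ and its adjoint $\cP^*$ have the form
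\[
\pm\lambda^2\partial_t-L+\sigma\lambda^2\,b\cdot j^2,\qquad b=\cO(1),
\]
with the upper sign for $\cP$. Their spatial parts are uniformly elliptic.
\item On $\{d\ge\rho\}$, in the coordinates $(x,t)$, the operators $\lambda^{-2}\cP$ and $\lambda^{-2}\cP^*$ have the form
\[
\pm\partial_t-\Delta_{g(t)}+b'\cdot\nabla+c',\qquad|b'|\le\frac C{|x|},\quad|c'|\le\frac C{|x|^2}+C\sigma,
\]
where $|x|^k|\nabla^k(g-g_\cC)|\le C\varepsilon$ for $k\le4$, and $|\partial_tg|\le C$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\nu_v$ and $H(v)$ be the normal and the mean curvature of the graph $y+v\nu$. Let $\hat\nu$ and $\hat H$ be those of $X_v$. Multiply the equation $\partial_tX_v\cdot\hat\nu=\hat H$ by $\lambda/(D\Psi_t\nu\cdot\hat\nu)$. Since $(D\Psi_t)^T\hat\nu$ is parallel to $\nu_v$, it becomes
\begin{equation}\label{full}
\lambda^2\partial_tv-\sigma\lambda^2\frac{(y+v\nu)\cdot\nu_v}{\nu\cdot\nu_v}+\lambda\frac{\partial_t\Psi_t\cdot\hat\nu-\hat H}{D\Psi_t\nu\cdot\hat\nu}=0.
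\end{equation}
After dilation by $1/d$, the map $\Psi_t$ differs from the identity by $O(\varepsilon d^2)$, with all derivatives. So \eqref{full} reads
\[
\lambda^2\partial_tv-\frac{H(v)}{\nu\cdot\nu_v}-\sigma\lambda^2r\,\mathcal A(y,j^1v/r)+\lambda^2r\,\mathcal B(y,t,j^2v/r)=0,
\]
where $\mathcal A$, $\mathcal B$ and their derivatives in the last variable are $\cO(1)$. Taylor expansion at $v=0$ gives \eqref{eq}, (2) and (3). The principal part of $\lambda^{-2}\cP$ is that of $-\Delta_g$, where $g$ is the metric induced by $X_0$.

We have $\mathcal A(y,0)=y\cdot\nu/r=\cO(r^{\gamma-1})$. The term $\mathcal B(y,t,0)$ is a smooth function of the position and the scale-invariant $2$-jet of $S$. The same function vanishes on the $2$-jets of $\cC$, because $\cC$ is minimal and $\Psi_t(\cC)$ is an MCF. By Lemma \ref{bubble}, it is therefore $\cO(r^{\gamma-1})$. This proves (1).

For (4), the linearization of the second term in \eqref{full} is $\sigma\lambda^2(y^\top\cdot\nabla v-v)$. With the angle $\psi=O(r^{-n/2})$ from Lemma \ref{bubble},
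\[
\partial_t|_y+\sigma\,y^\top\cdot\nabla=\partial_t|_x-\sigma\sin^2\psi\;x\cdot\nabla.
\]
On $\{d\ge\rho\}$ we have $1/r\le\lambda/\rho$, which is smaller than any power of $|t|$. So the last term is negligible, and so is the difference between $g$ and the metric induced on $\cC$ by $\Psi_t$. The third term of \eqref{full} contributes $-\Delta_g$ and lower order terms with scale-invariant bounds. Taking the adjoint preserves this form, since powers of $\lambda$ only add $O(\sigma)$ to $c'$.
\end{proof}

\begin{prop}[Carleman Estimate]\label{carleman}
There is $K$ with the following property. If $\zeta$ is a product of powers of $\lambda$ and $\mu$, and $t_1$ is small depending on $\zeta$, then
\[
\|\zeta e^\Phi\varphi\|\le C\|\zeta e^\Phi\lambda^{-2}\cP^*\varphi\|\qquad\text{for all }\varphi\in C_c^\infty(\cD).
\]
\end{prop}

\begin{proof}
Conjugation by $\zeta$ adds a potential of size $O(\sigma)$ to $\lambda^{-2}\cP^*$. Terms of this size are absorbed below by decreasing $t_1$. So we may insert or remove such weights freely, and we take $\zeta=1$. The constants in the three steps do not depend on $K$.

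\textbf{Step 1} (Inner region). Suppose that $\varphi$ is supported in $\{d\le4\rho\}$. Introduce the time $\varsigma$ with $d\varsigma=\lambda^{-2}dt$. The first inequality of Lemma \ref{heat}, applied to $\varphi/\lambda$, gives
\[
\|\lambda^{-2}L\varphi\|\le\|\lambda^{-2}\cP^*\varphi\|+C\|\sigma j^2\varphi\|.
\]
Lemma \ref{elliptic}(2), applied at each time with $R=4\rho/\lambda$, gives $\|\rho^{-2}j^2\varphi\|\le C\|\lambda^{-2}L\varphi\|$. By \eqref{scales} we conclude that
\begin{equation}\label{inner}
\|\rho^{-2}j^2\varphi\|\le C\|\lambda^{-2}\cP^*\varphi\|.
\end{equation}

\textbf{Step 2} (Outer region). Suppose that $\varphi$ is supported in $\{d\ge\rho\}$. In this step we use the coordinates $(x,t)$ and the gradient and measure of $g(t)$. This measure is comparable to $\lambda^n$ times that of $S$. Write $\Phi=\tau|x|^{4/3}$, where $\tau=K\rho^{-4/3}=K\mu^{12}$. On $\cC$ we have $\nabla^2|x|^{4/3}\ge\frac49|x|^{-2/3}g_\cC$. So for small $\varepsilon$,
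\[
\nabla^2\Phi\ge c\tau|x|^{-2/3}g,\qquad\nabla^2\Phi(\nabla\Phi,\nabla\Phi)\ge c\tau^3,\qquad|\Delta^2\Phi|\le\frac{C\tau}{|x|^{8/3}}\le\frac{C\tau^3}{K^2}.
\]
For $w=e^\Phi\varphi$ we have $e^\Phi(\partial_t+\Delta)\varphi=w_1+w_2-(\partial_t\Phi)w$, where
\[
w_1=\Delta w+|\nabla\Phi|^2w,\qquad w_2=\partial_tw-2\nabla\Phi\cdot\nabla w-(\Delta\Phi)w.
\]
Integration by parts gives
\begin{align*}
2\iint w_1w_2={}&\iint4\nabla^2\Phi(\nabla w,\nabla w)+\big(4\nabla^2\Phi(\nabla\Phi,\nabla\Phi)-\Delta^2\Phi\big)w^2\\
&+O\Big(\iint|\nabla w|^2+\mu\tau^2w^2\Big).
\end{align*}
The second line is the contribution of $w_1\partial_tw$. It and $(\partial_t\Phi)^2w^2\le C\mu^2\tau^2w^2$ are absorbed by the first line. Since $\tau|x|^{-2/3}|\nabla\Phi|^2\le C\tau^3$, for large $K$ we obtain
\begin{equation}\label{outer}
\iint e^{2\Phi}\big(\tau^3\varphi^2+\tau|x|^{-2/3}|\nabla\varphi|^2\big)\le C\iint e^{2\Phi}|(\partial_t+\Delta)\varphi|^2.
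\end{equation}
On $\{|x|\ge\rho\}$ we have $|x|^{-2}\le K^{-1}\tau|x|^{-2/3}$, $|x|^{-4}\le K^{-3}\tau^3$ and $\sigma^2=o(\tau^3)$. By Lemma \ref{equation}(4), we may therefore replace $\partial_t+\Delta$ by $\lambda^{-2}\cP^*$ in \eqref{outer}. Note that on $\{\rho\le d\le4\rho\}$ the bracket on the left is at least $cK\rho^{-4}|j^1\varphi|^2$.

\textbf{Step 3} (Gluing). For general $\varphi$, let $I_1$ and $I_2$ be the norms of $\rho^{-2}j^1\varphi$ on $\{d\le3\rho\}$ and on $\{3\rho\le d\le4\rho\}$. Let $I=\|e^\Phi\lambda^{-2}\cP^*\varphi\|$. The commutator of $\lambda^{-2}\cP^*$ with a cutoff function of $d/\rho$ is bounded by $C\rho^{-2}|j^1\varphi|$. Apply Step 1 with a cutoff between $3\rho$ and $4\rho$, and Step 2 with a cutoff between $\rho$ and $2\rho$. This gives
\begin{gather*}
I_1\le C(I+I_2),\\
K^{1/2}e^{3^{4/3}K}I_2+\|e^\Phi\varphi\|_{L^2(d\ge2\rho)}\le C\big(I+e^{2^{4/3}K}I_1\big).
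\end{gather*}
Substitute the first inequality in the second, and fix $K$ large enough to absorb $I_2$. The proposition follows.
\end{proof}

In what follows, $c$ denotes exponents that depend only on $n$ and on the number of derivatives involved. A \emph{box} at $(y,t)$ is the product of a ball in $S$ of radius comparable to $r\mu^{-14}$ with a time interval of length comparable to $\mu^{-28}$. On a box, each of $r,\lambda,\mu,e^\Phi$ varies by a bounded factor. So estimates on boxes may be multiplied by powers of these functions and summed.

\begin{lem}[Interior Estimates]\label{interior}
Let $\tilde\cP$ be $\cP$ or $\cP^*$.
\begin{enumerate}
\item For a box $\fB$ whose double $2\fB$ lies in $\cD$,
\[
\|j^{k+2}v\|_{L^2(\fB)}+\|\lambda^2r^2j^k\partial_tv\|_{L^2(\fB)}\le C\mu^c\big(\|r^2j^k\tilde\cP v\|_{L^2(2\fB)}+\|v\|_{L^2(2\fB)}\big).
\]
\item For a time interval $I$ of length comparable to $\mu^{-28}$,
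\[
\|v/r\|_{L^2(d\le\rho,\ t\in I)}\le C\mu^c\big\||r\tilde\cP v|+|\lambda^2rv|\big\|_{L^2(d\le4\rho,\ t\in2I)}.
\]
On $\{d\ge\rho\}$ we have the pointwise bound $|v|/r\le\mu^{18}|\lambda^2rv|$.
\end{enumerate}
\end{lem}

\begin{proof}
Cover $\fB$, with bounded overlap, by small parabolic cylinders of radius comparable to $r\mu^{-14}$ and duration comparable to $d^2\mu^{-28}$. After scaling one of them to unit size, $\tilde\cP$ is uniformly parabolic, and its coefficients are bounded with all derivatives. The usual interior $L^2$ estimates give (1).

For (2), take a cutoff $\chi$ equal to $1$ on the smaller set and supported in $\{d\le2\rho,\ t\in\frac32I\}$. On the support of $\nabla\chi$ we have $r^{-2}\le\lambda^2\rho^{-2}$. Therefore
\[
r\,|(\pm\lambda^2\partial_t-L)(\chi v)|\le r|\tilde\cP v|+C\mu^c\lambda^2r|j^2v|.
\]
Apply the second inequality of Lemma \ref{heat} to $\chi v$, with $d\varsigma=\lambda^{-2}dt$. Here $\ell\le C\mu^{13}$, and $\lambda$ is comparable to a constant on $2I$. Then estimate $\lambda^2r\,j^2v$ by (1).
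\end{proof}

Let $\cD_1=\cD\cap\{\lambda y\in V_1,\ t>-t_1/2\}$ and $\cD_2=\cD\cap\{\lambda y\in V_2,\ t>-t_1/4\}$. Fix $m=n+3$ and define
\[
\|f\|_{N}^2=\sum_{i+k\le m}\iint_{\cD_1}\mu^{2N}e^{-2\Phi}|j^k\partial_t^if|^2.
\]
The point of the next proposition is that it loses a fixed power of $\mu$, but no power of $\lambda$.

\begin{prop}[Right Inverse]\label{inverse}
There is $c_0=c_0(n)$ with the following property. For each $N$, if $t_1$ is small, there is a linear operator $\mathcal G$ such that, for all $f$ supported in $\cD_2$ with $\|rf\|_N<\infty$,
\[
\cP\mathcal Gf=f\quad\text{in }\cD_1,\qquad\|r^{-1}j^2\mathcal Gf\|_{N-c_0}\le C_N\|rf\|_N.
\]
\end{prop}

\begin{proof}
Let $\varphi\in C_c^\infty(\cD)$. Sum Lemma \ref{interior}(2) over time intervals, using that $\Phi$ is bounded on $\{d\le4\rho\}$ and that $r\le C/\lambda$. Then apply Proposition \ref{carleman} with $\zeta=\lambda\mu^{c-N}$. We get
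\begin{align*}
\|\mu^{-N}e^\Phi\varphi/r\|&\le C\|\mu^{c-N}e^\Phi\lambda^{-1}\cP^*\varphi\|+C\|\mu^{c-N}e^\Phi\lambda\varphi\|\\
&\le C\|\mu^{c-N}e^\Phi\lambda^{-1}\cP^*\varphi\|.
\end{align*}
So the functional $\cP^*\varphi\mapsto\iint f\varphi$ is well defined and bounded in the last norm. The Riesz representation theorem gives a weak solution $v=\mathcal Gf$ of $\cP v=f$ in $\cD$. It depends linearly on $f$, and
\begin{equation}\label{dual}
\|\mu^{N-c}e^{-\Phi}\lambda v\|\le C\|rf\|_N.
\end{equation}

Call a quantity \emph{controlled} if it can replace $\lambda v$ in \eqref{dual}, after increasing $c$ and shrinking $\cD$ slightly toward $\cD_1$. We prove by induction on $i\le m$ that
\[
r^{-1}j^{m-i+2}\partial_t^iv\quad\text{and}\quad\lambda^2r\,j^{m-i}\partial_t^{i+1}v\quad\text{are controlled.}
\]
First, $\lambda^2r\,\partial_t^iv$ is controlled: by \eqref{dual} if $i=0$, and by the induction hypothesis otherwise. Next, differentiate $\cP v=f$ in $t$ and use Lemma \ref{equation}(3). The difference $\cP\partial_t^iv-\partial_t^if$ is a combination of $\lambda^2\partial_t^{i'+1}v$ and $\lambda^2j^2\partial_t^{i'}v$ with $i'<i$, with coefficients $\cO(\mu^c)$. Since $\lambda^2r\le C/r$, it follows that $r\,j^{m-i}\cP\partial_t^iv$ is controlled. Now Lemma \ref{interior}(2) controls $\partial_t^iv/r$, and Lemma \ref{interior}(1), divided by $r$, completes the induction. No exponent $c$ in this argument depends on $N$.
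\end{proof}

\section{Smoothing the Conical Point}\label{nonlinear}

In this section we solve \eqref{eq}. We first reduce the error by an arbitrary power of $\mu$, to make up for the loss in Proposition \ref{inverse}.

\begin{lem}[Approximate Solution]\label{approx}
For each $N'$ there is a smooth function $v^*$ on $\cD$ such that
\[
v^*=\cO(r^\gamma),\qquad v^*=\cO(\lambda^{1/5}r),\qquad E+\cP v^*=\cO(\mu^{-N'}e^\Phi r^{\gamma-2}).
\]
\end{lem}

\begin{proof}
Let $\chi$ be a cutoff function of $\mu^8d$, equal to $1$ for $\mu^8d\le1$ and to $0$ for $\mu^8d\ge2$. On its support, $\sigma d^2\le C\mu^{-2}(\mu^8d)^{1/4}$. Let $\mathcal T$ be the right inverse of $L$ from Lemma \ref{elliptic}, and define
\[
f_1=\chi E,\qquad v_k=\mathcal Tf_k,\qquad f_{k+1}=\chi(\cP+L)v_k.
\]
The operator $\mathcal T$ does not depend on time. By Lemma \ref{equation}(3), the operator $\cP+L$ maps $\cO(g)$ to $\cO(\sigma d^2r^{-2}g)$. So by induction and Schauder estimates,
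\[
f_k=\cO\big(\mu^{-2k}(\mu^8d)^{1/4}r^{\gamma-2}\big),\qquad v_k=\cO\big(\mu^{-2k}(\mu^8d)^{1/4}r^\gamma\big).
\]
Put $v^*=\chi\sum_{k\le N'}v_k$. The first two bounds follow. Where $\mu^8d\le1$, the sum telescopes and $E+\cP v^*=f_{N'+1}$. Elsewhere $E+\cP v^*=\cO(\sigma r^{\gamma-2})$ and $\Phi\ge\mu^{4/3}$. The third bound follows in both regions.
\end{proof}

\begin{prop}[A Local Singular Flow]\label{local}
For some $t_0>0$, equation \eqref{eq} has a smooth solution $v$ on $\{\lambda y\in V_3,\ -t_0<t<0\}$. The images $M_t$ of $X_v(\cdot,t)$ form an embedded MCF with
\[
\|H_{M_t}\|_{L^\infty}\le C,\qquad C^{-1}\lambda^{-1}\le\|A_{M_t}\|_{L^\infty}\le C\lambda^{-1}.
\]
Away from $O$ the flow extends smoothly to $t=0$, with $M_0=\Psi_0(\cC\cap V_3)$.
\end{prop}

\begin{proof}
Let $\chi=\cO(1)$ be a cutoff function of $(\lambda y,t/t_0)$ which equals $1$ on the stated set and is supported in $\cD_2\cap\{t>-2t_0\}$. Abbreviate $Q(v)=Q(y,t,j^2v/r)$. We look for a fixed point of
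\[
\mathcal F(w)=-\mathcal G\big[\chi\big(E+\cP v^*+r^{-1}Q(v^*+w)\big)\big]
\]
in the ball $\|j^2w/r\|_{N-c_0}\le1$.

Let $H^m(\fB)$ denote the Sobolev space on a box $\fB\subset\cD_1$ rescaled to unit size. It is an algebra and it embeds in $C^1$. Up to factors $\mu^{\pm c}$, the part of $\|f\|_N$ coming from $\fB$ is comparable to $\mu^Ne^{-\Phi}r^{n/2}\|f\|_{H^m(\fB)}$. Furthermore,
\[
e^\Phi r^{-n/2}\le C\qquad\text{on }\cD.
\]
Indeed, $\Phi\le K$ for $d\le\rho$, while for $d\ge\rho$ we have $1/r\le\lambda/\rho$ and can use \eqref{scales}. So for $w$ in the ball,
\begin{equation}\label{pointwise}
\|j^2w/r\|_{H^m(\fB)}\le C\mu^{c-N}e^\Phi r^{-n/2}\le C\mu^{c-N}.
\end{equation}
For $w$ and $w'$ in the ball, Lemma \ref{equation}(2) and Lemma \ref{approx} now give
\[
\|\chi(Q(v^*+w)-Q(v^*+w'))\|_{H^m(\fB)}\le C\mu^c(\lambda^{1/5}+\mu^{-N})\|j^2(w-w')/r\|_{H^m(\fB)}.
\]
Sum over boxes covering the support of $\chi$, and apply Proposition \ref{inverse}. The Lipschitz constant of $\mathcal F$ is then at most
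\[
C\sup_{-2t_0<t<0}\mu^c(\lambda^{1/5}+\mu^{-N}).
\]
Here $c$ depends only on $n$, and $C$ does not depend on $t_0$. Fix $N>c$. Then this constant tends to $0$ with $t_0$.

Next, $r(E+\cP v^*)$ and $Q(v^*)=\cO(\sigma\lambda^{1/5}r^{\gamma-1})$ are both $\cO(\mu^{-N'}e^\Phi r^{-n/2})$. The integral of $r^{-n}$ over a time slice of $\cD$ is $O(\mu^{13})$. If we fix $N'=N+14m+7$, then the norm of $\mathcal F(0)$ also tends to $0$ with $t_0$. So for small $t_0$, the map $\mathcal F$ is a contraction of the ball. Let $w$ be its fixed point. Then $v=v^*+w$ solves \eqref{eq} where $\chi=1$, and it is smooth by parabolic regularity.

By \eqref{pointwise}, Lemma \ref{approx} and \eqref{scales}, for $t$ near $0$ we have
\begin{equation}\label{final}
\sup_y\frac{|j^2v|}r\to0,\qquad|j^2v|+|\partial_tv|\le C\mu^ce^\Phi r^\gamma\le\lambda^{-1/2}.
\end{equation}
By the first relation, the graph $y+v\nu$ is embedded and misses $O$. Since $\Psi_t$ is injective, $M_t$ is embedded. The same relation shows that $|A_{M_t}|\le C/d$ and that $\lambda^{-1}M_t\to S$ locally in $C^2$. This gives the two bounds for $A_{M_t}$.

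The mean curvature of $M_t$ is its normal velocity. By \eqref{full} and \eqref{final},
\[
|H_{M_t}|\le|\partial_t\Psi_t|+C\sigma\lambda\big(|y\cdot\nu|+|j^1v|\big)+C\lambda|\partial_tv|\le C+C\sigma\lambda^{1/2}\le C.
\]
Finally, away from $O$ the $C^2$ distance between $M_t$ and $\Sigma_t^*$ is $O(\lambda^{1/2})$. Interior estimates for graphical MCF give smoothness up to $t=0$.
\end{proof}

\section{Proof of the Main Theorems}\label{main}

\begin{thm}\label{surfaces}
Let $U\subset\R^3$ have smooth, mean convex boundary. Let $\{\Sigma_t\}_{0\le t<T}$, with $T<\infty$, be a compact, embedded MCF moving freely in $U$. If \eqref{small} holds, then the second fundamental form is uniformly bounded and the flow extends beyond time $T$.
\end{thm}

\begin{proof}
By \eqref{small}, the flow stays in a compact subset of $\overline U$. By Propositions \ref{compact} and \ref{one}, each point of this set has a neighborhood in which $A_{\Sigma_t}$ stays bounded. So $A_{\Sigma_t}$ is uniformly bounded, and the flow extends by \cite{S}.
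\end{proof}

\begin{thm}\label{counter}
Let $3\le n\le6$. There are a bounded domain $U\subset\R^{n+1}$ with smooth, strictly mean convex boundary, and a compact, embedded MCF $\{\Sigma_t\}_{0\le t<T}$ moving freely in $U$, with $T<\infty$, which satisfies both \eqref{bounded} and \eqref{rate}. As $t\nearrow T$, it converges smoothly away from one point of $U$.
\end{thm}

\begin{proof}
Take $M_t$ from Proposition \ref{local}, take $W$ and $\Omega$ from Lemma \ref{domain}, and put $\Xi=\Psi_0(\partial\Omega)\subset M_0$. If $\varepsilon$ is small, then \eqref{weighted} and Proposition \ref{background}(3) give, for $H=H_{M_0}$,
\begin{equation}\label{true}
H\ne0\quad\text{and}\quad H_\Xi+\frac{\partial_{\mathbf n}H}H>0\qquad\text{on }\Xi.
\end{equation}
Here $H_\Xi$ is the mean curvature of $\Xi$ in $M_0$. The hypersurface $\Psi_0(\partial W)$ meets $M_0$ along $\Xi$ at an angle $\frac\pi2+O(\varepsilon)$. A smooth perturbation of size $O(\varepsilon)$ corrects this angle. We obtain a strictly mean convex domain $W'\Subset\Psi_0(V_3)$ which contains $O$ and whose boundary meets $M_0$ orthogonally, exactly along $\Xi$.

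On a collar of $\Xi$ in $M_0$, use coordinates $(z,s)$, where $z\in\Xi$ and $s$ is the outward signed distance. For $t\le0$ let $\Theta(z,s,t)\in M_t$ be the normal trajectory that ends at $(z,s)$. Extend $\Theta$ smoothly to small $t>0$. Since $H\ne0$, it is a coordinate system on a neighborhood of $\Xi$ in $\R^{n+1}$. For $t\le0$ the Euclidean metric in these coordinates is
\begin{equation}\label{lapse}
H_{M_t}^2\,dt^2+g_t,\qquad\text{where}\quad\partial_t\log d\mathrm{vol}_{g_t}=-H_{M_t}^2.
\end{equation}
The hypersurface $\Gamma_0=\{s=0\}$ contains the normal trajectories of the points of $\Xi$. So it meets $M_t$ orthogonally for all $t\le0$ near $0$. By \eqref{lapse}, its mean curvature along $\Xi$ is $H_\Xi+\partial_{\mathbf n}H/H$, which is positive by \eqref{true}.

Near $\Xi$, the hypersurface $\partial W'$ is a graph $s=k(z,t)$. It is tangent to $\Gamma_0$ along $\Xi$, so $k=O(t^2)$. For small $\delta>0$, choose a logarithmic cutoff $0\le\chi(t)\le1$ which equals $1$ near $0$, vanishes for $|t|\ge\delta$, and satisfies $|t\chi'|+|t^2\chi''|\le\delta$. Replace $k$ by $(1-\chi)k$. The new graph has mean curvature
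\[
(1-\chi)H_{\partial W'}+\chi H_{\Gamma_0}+O(\delta)>0.
\]
We have thus found a smooth, strictly mean convex domain $U$ whose boundary agrees with $\Gamma_0$ near $\Xi$ and meets $M_0$ only along $\Xi$.

For $t$ near $0$, smooth convergence shows that $M_t$ meets $\partial U$ only along $\Theta(\Xi,0,t)$. It does so orthogonally. Hence $M_t\cap\overline U$ is a compact, embedded MCF moving freely in $U$. Its boundary converges smoothly to $\Xi$, so its perimeter is bounded. The other assertions follow from Proposition \ref{local} after a translation of time.
\end{proof}

\begin{thm}\label{closed}
Let $3\le n\le6$. There are a smooth Riemannian metric on $\R^{n+1}$, Euclidean near $O$ and outside a compact set, and an MCF $\{\Sigma_t\}_{0\le t<T}$ of closed, embedded hypersurfaces in this metric, with $T<\infty$, which has uniformly bounded mean curvature and satisfies \eqref{rate}. As $t\nearrow T$, it converges smoothly away from $O$.
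\end{thm}

\begin{proof}
We use the converse of \eqref{lapse}. Let $g_t$ be any smooth family of metrics with $q=-\partial_t\log d\mathrm{vol}_{g_t}>0$. In the metric $q\,dt^2+g_t$, the slices have mean curvature vector $\partial_t$. So they form an MCF.

Cap off $\cC$ outside a large ball, by running its profile curve orthogonally into an axis, and apply $\Psi_0$. This gives a closed, embedded, two-sided hypersurface $\hat M\supset M_0$ which is smooth except at $O$. Let $\hat M'$ be the part of $\hat M$ outside $\Psi_0(\Omega_0)\cup\{O\}$, enlarged by a thin collar of $\Xi_0=\Psi_0(\partial\Omega_0)$.

By Lemma \ref{jacobi}(3) and Proposition \ref{background}(3), we have $H_{M_0}>0$ along all of $\Xi_0$. So the normal trajectories $\Theta(x,t)$ of $M_t$ near $\Xi_0$ all cross $\hat M$ in the direction of its unit normal $\nu$. Extend them smoothly to $t>0$, and patch them with $x+t\nu(x)$ by a cutoff in $x$. We get an embedding $\Theta:\hat M'\times(-\delta,\delta)\to\R^{n+1}$ with $\Theta(x,0)=x$.

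For $t\le0$, extend the metrics $g_t$ of \eqref{lapse} from a two-sided collar of $\Xi_0$ to $\hat M'$, keeping $q>0$. To do so, patch them with $e^{-t}g_{\hat M}$ by a cutoff in $x$. Then rescale conformally, so that the volume form is the corresponding convex combination of the two decreasing volume forms.

The difference between $q\,dt^2+g_t$ and the Euclidean metric is a smooth tensor on $\hat M'\times(-\delta,0]$ which vanishes for $x$ in the collar. Extend it smoothly across $t=0$, keeping this property. Multiply it by a cutoff in $t$ which has small support and equals $1$ near $0$, and add the result to the Euclidean metric. We obtain a smooth metric on $\R^{n+1}$. It is Euclidean outside a compact set disjoint from $\Psi_0(\overline\Omega_0)\cup\{O\}$.

For $t<0$ near $0$, join $\Theta(\hat M',t)$ to the compact part of $M_t$ bounded by $\Theta(\Xi_0,t)$. The result is a closed, embedded MCF in the new metric. It is smooth up to $t=0$ away from $O$, and it agrees with $M_t$ near $O$. Proposition \ref{local} and a translation of time complete the proof.
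\end{proof}

\end{document}
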